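# Magic angles for the Schrödinger equation of twisted bilayer graphene

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Schrödinger operator on $\mathbb R^3$ that describes two honeycomb layers at distance $d$. The layers are twisted by a small angle $\theta$, and may also be strained and corrugated on the moiré scale. The operator is in general not periodic in any direction.

We expand its resolvent, in operator norm, near the Dirac energy. The leading term is the resolvent of a system of Dirac operators with an explicit interlayer coupling. For a rigid twist this system is the Bistritzer–MacDonald Hamiltonian. We thereby derive that model from the Schrödinger equation, for both spectrum and dynamics, at commensurate and incommensurate angles.

We then prove that magic angles occur for the Schrödinger operator itself. For a class of relaxed and corrugated bilayers we find one explicit angle at which the spectrum near the Dirac energy collapses to an isolated cluster. Strong corrugation makes the cluster arbitrarily narrow compared with the gaps around it.

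## 1. Introduction

Two sheets of graphene with a small relative rotation form a long-wavelength moiré pattern. Bistritzer and MacDonald [BM11], following [LPC07], described the electrons of this bilayer by two Dirac operators coupled through a moiré-periodic matrix. They predicted *magic angles*, at which the central bands become almost flat. Superconductivity was later observed near the first of these angles [C+18].

The mathematical theory of magic angles takes an effective model as its starting point, most often the chiral model of [TKV19]. The underlying Schrödinger operator is quite different. It lives on the atomic scale and, for all but countably many angles, it has no band structure. This leaves two questions.

(i) Does the Bistritzer–MacDonald model describe the spectrum of the Schrödinger operator?

(ii) Can the Schrödinger operator of a twisted bilayer have a magic angle?

We answer both in the regime of weak interlayer tunneling. Our approach adapts the resolvent expansion that Drouot and Weinstein [DW20] developed for edge states. The consequences of Theorems 5.1 and 5.3 are as follows.

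- The effective model approximates the Schrödinger operator in the norm resolvent sense, with a power rate. No arithmetic condition on $\theta$ is needed.
- Its coefficients are given by formulas in the Bloch modes of one layer. For a rigid twist, the AA and AB tunneling amplitudes are equal.
- The expansion is uniform over slowly varying strains and corrugations.
- A class of relaxed bilayers has a magic angle, given in closed form.

### 1.1. Honeycomb layers and Dirac points

One layer is modeled by $H^0=-\Delta+V(x,z)$ on $L^2(\mathbb R^2_x\times\mathbb R_z)$. The potential has the symmetries of graphene and is compactly supported in $z$. We assume that $H^0$ is a semi-metal at an energy $E_D<0$. That is, $E_D$ is attained only at two conical points, with quasimomenta $\pm K$. The Bloch modes at these points decay away from the layer like $e^{-\gamma|z|}$, where $\gamma=(|K|^2-E_D)^{1/2}$.

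### 1.2. Twisted bilayers

Our small parameter is the tunneling amplitude
$$\delta=e^{-\gamma d}.$$
The twist competes with tunneling when $\theta$ is comparable to $\delta$. We therefore write $2\sin(\theta/2)=\kappa\delta$ with $\kappa$ bounded. The bilayer operator $H^\delta$ is defined in §3.

### 1.3. Summary of main results

Theorem 5.1 provides an explicit bounded operator $J$, an effective Hamiltonian $\mathfrak H$ on $L^2(\mathbb R^2,\mathbb C^8)$ and an exponent $\nu>0$ such that, for $\zeta$ away from the spectrum of $\mathfrak H$,
$$
(H^\delta-E_D-\delta\zeta)^{-1}=\delta^{-1}J(\mathfrak H-\zeta)^{-1}J^*+O(\delta^{\nu-1}).
$$
The eight components correspond to two valleys, two layers and two sublattices.

Theorem 5.3 concerns bilayers that lock into Bernal (AB or BA) stacking on a periodic family of discs, and are further apart elsewhere. Their magic angle is given by
$$
2\sin\frac{\theta_*}{2}=\frac{3\,\Gamma(1/3)^3}{2\pi^2}\,\frac{\gamma c^2}{|v|}\Big(\int b\Big)\,e^{-\gamma d}.
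$$
Here $v$ is the Fermi velocity, $c$ is the amplitude of the tail of the Bloch modes, and $b$ is the tunneling profile on one disc.

The deformation in Theorem 5.3 is an idealization of lattice relaxation. We prescribe it and do not derive it from an elastic energy. For the rigid bilayer we identify the effective model, but we do not prove that it has a magic angle.

### 1.4. Relation to earlier work

The closest result is that of Watson, Kong, MacDonald and Luskin [WKML23], extended in [QKLW25]. They derive Bistritzer–MacDonald dynamics for wave packets, starting from a tight-binding model with assumptions on the hopping function. Cancès, Garrigue and Gontier [CGG23] start from a continuum Schrödinger operator, and their derivation is formal. Cancès and Meng [CM23] expand the density of states of a two-scale continuum model as $\theta\to0$, with test functions that do not resolve the moiré energy scale.

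Flat bands of the chiral model are studied in [TKV19, BEWZ22]. Computer-assisted proofs that it has a real magic angle appear in [WL21, BHZ23]. To our knowledge, neither a resolvent approximation nor a magic angle has previously been established for the Schrödinger operator.

From [DW20] we take the separation into components near and far from the Dirac points, the form of the expansion, and the observation that coupling between valleys is non-resonant. See [AW26] for an extension to incommensurate line defects.

A new difficulty arises here. The second layer is not an $O(\delta)$ perturbation of the first. Waves with small in-plane momentum tunnel with amplitude $e^{-\sqrt{-E_D}\,d}$, which is much larger than $\delta$. We handle this in §6.2 with a Faddeev-type splitting of the wave function.

Several other ingredients have known antecedents. The coupling formula is an instance of Bardeen's tunneling formula [B61]. Effective models for deformed layers appear in the physics literature [NK17, Ba19, GRW21]. The construction of flat-band states by multiplication with meromorphic functions comes from [TKV19].

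### 1.5. Organization of the paper

In §2 we state the hypotheses on one layer and show that they can be met. In §3 we construct the bilayer. The effective Hamiltonian is derived in §4, and the main results appear in §5. We prove the resolvent expansion in §6 and compute the flat bands in §7.

### 1.6. Notation and conventions

- We identify $\mathbb R^2$ with $\mathbb C$, so that $x\cdot y=\operatorname{Re}(x\bar y)$. We write $D=-i\nabla$ and $\bar\partial=\frac12(\partial_1+i\partial_2)$. The Pauli matrices are $\sigma_1,\sigma_2$, and $\sigma\cdot D=\sigma_1D_1+\sigma_2D_2$.
- We set $\tau=e^{2\pi i/3}$ and $\Lambda=\mathbb Z+\tau\mathbb Z$. This lattice has fundamental cell $\Omega$ and dual lattice $\Lambda^*$.
- We set $K=4\pi/3$ and $K_n=\tau^nK$ for $n=0,1,2$. The $K_n$ are the shortest vectors of $K+\Lambda^*$. All its other vectors have length at least $2K$.
- We set $s_0=i/\sqrt3$. The honeycomb is $\mathbb H=\{s_0,-s_0\}+\Lambda$.
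- Inner products are antilinear in the first variable. Norms without subscript are $L^2$ norms or $L^2$ operator norms.

## 2. Honeycomb layers

### 2.1. Dirac points and the no-fold condition

Let $V\in C^\infty(\mathbb R^3)$ be real, $\Lambda$-periodic in $x$ and supported in $|z|\le z_0$. We assume that $V$ is invariant under each of
$$x\mapsto\tau x,\qquad x\mapsto-x,\qquad x\mapsto\bar x,\qquad z\mapsto-z.$$

Let $L^2_k$ be the space of functions with $f(x+\lambda,z)=e^{ik\cdot\lambda}f(x,z)$ for $\lambda\in\Lambda$. Its inner product is $|\Omega|^{-1}\int_{\Omega\times\mathbb R}\bar fg$. We write $H^0_k$ for $H^0$ acting on $L^2_k$. Its spectrum is discrete below $0$. The rotation $\mathcal Rf(x,z)=f(\bar\tau x,z)$ acts on $L^2_K$.

**(H1) Dirac point.** For some $E_D<0$, the kernel of $H_K^0-E_D$ has an orthonormal basis $\Phi_1,\Phi_2$ with
$$
\mathcal R\Phi_1=\tau\Phi_1,\qquad \Phi_2(x,z)=\overline{\Phi_1(-x,z)},\qquad v:=\langle\Phi_2,2D_1\Phi_1\rangle\neq0 .
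$$

**(H2) No-fold condition.** If $E_D\in\sigma(H^0_k)$, then $k\in\pm K+\Lambda^*$.

These are the analogs for a layer in $\mathbb R^3$ of the hypotheses in [FW12, DW20]. The kernel at $-K$ is spanned by $\overline{\Phi_1},\overline{\Phi_2}$. Both $\Phi_j$ have the same parity $\varsigma\in\{\pm1\}$ in $z$.

### 2.2. Tails of the Bloch modes

Let $\gamma_p=(|p|^2-E_D)^{1/2}$. We expand $\Phi_j=-(-\Delta-E_D)^{-1}V\Phi_j$ in a Fourier series in $x$. For $z>z_0$ this gives
$$
\Phi_j(x,z)=\sum_{p\in K+\Lambda^*}c_j(p)\,e^{ip\cdot x-\gamma_pz},\qquad c_j(p)=-\frac1{2\gamma_p}\big\langle e^{ip\cdot x+\gamma_pz},V\Phi_j\big\rangle. \tag{2.1}
$$

**(H3) Non-degeneracy.** $c:=c_1(K)\ne0$.

We fix the phase of $\Phi_1$ so that $c>0$. The symmetries in (H1) then give
$$c_1(K_n)=\bar\tau^nc,\qquad c_2(K_n)=\tau^nc.$$
Set
$$
\gamma=\gamma_K,\qquad \nu=\min\Big(\frac{\gamma_{2K}}{\gamma}-1,\ \frac12\Big)>0,\qquad w=-2\varsigma\gamma c^2 .
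$$
By (2.1) and elliptic regularity, all derivatives of $\Phi_j$ are $O(e^{-\gamma|z|})$. Moreover, for $z\ge z_0+1$,
$$
\Phi_j(x,z)=e^{-\gamma z}\sum_{n=0}^2c_j(K_n)e^{iK_n\cdot x}+O\big(e^{-(1+\nu)\gamma z}\big). \tag{2.2}
$$

### 2.3. Matrix elements

**Proposition 2.1.** *The number $v$ is real. There are $g_0,g_1\in\mathbb R$ such that, for $\xi\in\mathbb R^2$ and every real symmetric $2\times2$ matrix $e$,*
$$
\big[\langle\Phi_j,2\xi\cdot D\,\Phi_l\rangle\big]_{jl}=v\,\sigma\cdot\xi,\qquad
\big[\langle\Phi_j,2D\cdot eD\,\Phi_l\rangle\big]_{jl}=g_0\operatorname{tr}e+\frac{g_1}2\begin{bmatrix}0&\hat e\\ \overline{\hat e}&0\end{bmatrix}.
$$
*Here $D$ acts in $x$ and $\hat e=e_{11}-e_{22}+2ie_{12}$. In addition, $\langle\Phi_j,\partial_{x_i}\partial_z\Phi_l\rangle=0$.*

*Proof.* Both matrices are Hermitian. Conjugation by $\mathcal R$ replaces $\xi$ by $\tau\xi$, replaces $\hat e$ by $\tau^2\hat e$, and preserves $\operatorname{tr}e$. Since $\mathcal R\Phi_1=\tau\Phi_1$ and $\mathcal R\Phi_2=\bar\tau\Phi_2$, these substitutions preserve the diagonal entries and multiply the $(2,1)$ entry by $\tau$. Hence the diagonal entries are $0$ and multiples of $\operatorname{tr}e$, respectively. The $(2,1)$ entries are multiples of $\xi_1+i\xi_2$ and of $\overline{\hat e}$.

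The function $\Phi_1(\bar x,z)$ lies in the kernel and has $\mathcal R$-eigenvalue $\bar\tau$, so it is a multiple of $\Phi_2$. Comparing the coefficients of $e^{iK\cdot x}$ in (2.1) shows that it equals $\Phi_2$. This reflection symmetry makes the two diagonal entries equal and the constants real. The last identity follows from parity in $z$. ∎

### 2.4. Layers that satisfy the hypotheses

The next result is a three-dimensional counterpart of the strong binding analysis in [FLW18].

**Proposition 2.2.** *Let $W\ge0$ be a radial function in $C_c^\infty(\mathbb R^3)$ such that $-\Delta-W^2$ has lowest eigenvalue $-1$. For $L$ large,*
$$V(x,z)=-L^2\sum_{p\in\mathbb H}W^2\big(L(x-p),Lz\big)$$
*satisfies* (H1)–(H3).

*Proof.* 1. Dilate by $L$, and consider energies $L^2E$ with $E$ near $-1$. Let $Y_E(r)=e^{-\sqrt{-E}\,r}/(4\pi r)$. By the Birman–Schwinger principle, the kernel of $H^0_k-L^2E$ is isomorphic to that of $B(k,E)-1$. Here $B$ acts on $L^2(\mathbb R^3)^2$, with one component for each sublattice. Its entries are sums over pairs of wells of translates of $WY_EW$, weighted by Bloch phases.

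The on-site term has a simple top eigenvalue $\mu(E)$, with a radial eigenfunction $\varphi_E\ge0$. The function $\mu$ is strictly increasing and $\mu(-1)=1$. The nearest neighbor terms have kernels comparable to $\varrho\, W\otimes W$, where $\varrho=Y_E(L/\sqrt3)$. All other wells are at distance at least $L$. Their total contribution is $O(\varrho^{3/2})$, together with its $k$-derivatives.

2. The Schur complement of $B-1$ on $\varphi_E\otimes\mathbb C^2$ is therefore
$$
S(k,E)=\mu(E)-1+\varrho'\begin{bmatrix}0&\Gamma_0(k)\\ \overline{\Gamma_0(k)}&0\end{bmatrix}+O_{C^1_k}(\varrho^{3/2}),\qquad \varrho'\asymp\varrho .
$$
Here $\Gamma_0$ is the usual sum of three phases of the honeycomb model. It satisfies $|\Gamma_0(k)|\asymp r(k):=\operatorname{dist}(k,\pm K+\Lambda^*)$.

At $k=K$, the two basis vectors have $\mathcal R$-eigenvalues $\tau$ and $\bar\tau$. They are exchanged by $f\mapsto\overline{f(-x,z)}$. Thus $S(K,E)$ is a real scalar. By continuity it vanishes at some $E_*$, and $E_*\to-1$ as $L\to\infty$. Set $E_D=L^2E_*$.

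3. By complex conjugation, $S(-K,E_*)=0$ as well. So the error term in $S(k,E_*)$, together with $\mu(E_*)-1$, is $O(\varrho^{3/2}r(k))$. For $L$ large and fixed we obtain
$$\|(H^0_k-E_D)^{-1}\|\le C/r(k).$$
This proves (H2). It also proves $v\neq0$, since otherwise $H^0_k$ would have an eigenvalue within $O(r(k)^2)$ of $E_D$.

Finally, up to a relative error $O(\varrho)$, the function $V\Phi_1$ is a multiple of $W\varphi_{E_*}$ on the wells of one sublattice and vanishes on the others. By (2.1), $c$ is a nonzero multiple of
$$\int W\varphi_{E_*}\,e^{(-iK\cdot x+\gamma z)/L}+O(\varrho).$$
This tends to $\int W\varphi_{-1}e^{z}>0$. ∎

From now on $V$ is any potential satisfying (H1)–(H3).

## 3. The bilayer Hamiltonian

### 3.1. Deformed layers

We label the upper and lower layers by $+$ and $-$. Let $u_\pm:\mathbb R^2\to\mathbb R^2$ be in-plane displacements and let $h:\mathbb R^2\to\mathbb R$ be a corrugation. We call them *$M$-admissible* if they are smooth and
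$$\|\nabla u_\pm\|_{C^3}+\|h\|_{C^4}\le M.$$
The $u_\pm$ may be unbounded, and all three functions may depend on $\delta$. Set
$$
F_\pm(x,z)=\Big(x+u_\pm(\delta x),\ z\mp\tfrac12\big(d+h(\delta x)\big)\Big),\qquad V_\pm=V\circ F_\pm .
$$
For small $\delta$ the maps $F_\pm$ are diffeomorphisms. We define
$$
H_\pm=-\Delta+V_\pm,\qquad H^\delta=-\Delta+V_++V_-,
$$
with domain $H^2(\mathbb R^3)$. The slow variable is $X=\delta x$. The field $s=u_+-u_-$ records the local stacking.

### 3.2. The rigid twist

Let $2\sin(\theta/2)=\kappa\delta$. A rigid twist corresponds to
$$
u_\pm(X)=\delta^{-1}(e^{\pm i\theta/2}-1)X,\qquad h=0. \tag{3.1}
$$
These are admissible for bounded $\kappa$, and $s(X)=i\kappa X$.

### 3.3. Relaxed and corrugated bilayers

Bernal stacking corresponds to $s\in\mathbb H$. Fix two real radial functions on $\mathbb C$:

- $f\in C_c^\infty(|Z|<\frac14)$, with $f=1$ for $|Z|\le\frac18$ and $\int|Z|^2f=0$;
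- $b\in C_c^\infty(|Z|<\frac18)$, with $b\ge0$ and $b\not\equiv0$.

Given $\kappa,\epsilon>0$, we write $Z=i\kappa X$ and set
$$
u_\pm=\delta^{-1}(e^{\pm i\theta/2}-1)X\mp\frac12\sum_{p\in\mathbb H}f(Z-p)(Z-p),\qquad
e^{-\gamma h}=\epsilon+\sum_{p\in\mathbb H}b(Z-p). \tag{3.2}
$$
The discs of radius $\frac14$ about the points of $\mathbb H$ are disjoint. For $|Z-p|\le\frac18$ we have $s=p$, so the layers are locally untwisted and Bernal stacked. Outside these smaller discs, the distance between the layers is $d+\gamma^{-1}\log(1/\epsilon)$.

## 4. Multiscale analysis and the effective Hamiltonian

Let $\Phi=(\Phi_1,\Phi_2,\overline{\Phi_1},\overline{\Phi_2})^\top$. For $\beta=(\beta_+,\beta_-)$ with $\beta_\pm\in L^2(\mathbb R^2,\mathbb C^4)$, define
$$
J_\pm\beta_\pm(x,z)=\delta\,\Phi\big(F_\pm(x,z)\big)^\top\beta_\pm(\delta x),\qquad J\beta=J_+\beta_++J_-\beta_- .
$$
These operators are bounded uniformly in $\delta$.

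The effective Hamiltonian of the valley $K$ is
$$
\mathcal H=\begin{bmatrix}\mathcal D_+&T\\T^*&\mathcal D_-\end{bmatrix},\qquad
\mathcal D_\pm=v\,\sigma\cdot D+g_0\operatorname{div}u_\pm+g_1\begin{bmatrix}0&\bar\partial u_\pm\\ \overline{\bar\partial u_\pm}&0\end{bmatrix},
$$
$$
T(X)=w\,e^{-\gamma h(X)}\sum_{n=0}^2e^{-iK_n\cdot s(X)}\begin{bmatrix}1&\bar\tau^n\\ \tau^n&1\end{bmatrix}. \tag{4.1}
$$
The valley $-K$ is described by the complex conjugate operator $\overline{\mathcal H}$. We group the components of $\beta$ by valley and set
$$\mathfrak H=\mathcal H\oplus\overline{\mathcal H}.$$
This operator is self-adjoint on $H^1(\mathbb R^2,\mathbb C^8)$, and its graph norm is uniformly equivalent to the $H^1$ norm.

For the rigid twist (3.1) we have $\bar\partial u_\pm=0$ and $\operatorname{div}u_\pm=O(\delta)$. Up to a scalar $O(\delta)$, the operator $\mathcal H$ is then the Bistritzer–MacDonald Hamiltonian
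$$
\mathcal H_{\rm BM}=\begin{bmatrix}v\,\sigma\cdot D&T_{\rm BM}\\T_{\rm BM}^*&v\,\sigma\cdot D\end{bmatrix},\qquad
T_{\rm BM}=w\sum_{n=0}^2e^{-iq_n\cdot X}\Big(1+\sigma_1\cos\tfrac{2\pi n}3+\sigma_2\sin\tfrac{2\pi n}3\Big),
$$
where $q_n=-i\kappa K_n$.

Throughout §§4 and 6, constants depend only on $V$ and $M$. We use the norm
$$\|\beta\|_*=\|\beta\|_{H^1}+\delta\|\beta\|_{H^2}.$$

**Lemma 4.1.** *Let $P$ be a smooth function on $\mathbb R^2$ with $P(y+\lambda)=e^{ik\cdot\lambda}P(y)$ for $\lambda\in\Lambda$, where $k\in\{0,\pm2K\}$. Let $[P]$ be its mean if $k=0$, and $[P]=0$ otherwise. Then*
$$
\Big|\int\Big(P\big(\delta^{-1}X+u_\pm(X)\big)-[P]\Big)a(X)\,dX\Big|\le C_P\,\delta\,\|a\|_{W^{1,1}} .
$$

*Proof.* Since $2K\notin\Lambda^*$, the frequencies of $P-[P]$ are bounded away from $0$. Hence $P-[P]=\operatorname{div}Q$, with $Q$ and $\nabla Q$ bounded. The factor multiplying $a$ therefore equals
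$$\delta\operatorname{div}_X\big[Q(\delta^{-1}X+u_\pm(X))\big]+O(\delta).$$
We integrate by parts. ∎

**Proposition 4.2.** *Let $\mu=\frac12\sqrt{-E_D}$. Then*
$$
\big\|e^{\mu|z\mp d/2|}(H_\pm-E_D)J_\pm\beta_\pm\big\|\le C\delta\|\beta_\pm\|_*,\qquad \|V_\mp J_\pm\beta_\pm\|\le C\delta\|\beta_\pm\|. \tag{4.2}
$$
*Furthermore,*
$$
\big|\langle J\alpha,J\beta\rangle-\langle\alpha,\beta\rangle\big|\le C\delta^\nu\|\alpha\|_{H^1}\|\beta\|_{H^1}, \tag{4.3}
$$
$$
\big|\delta^{-1}\langle J\alpha,(H^\delta-E_D)J\beta\rangle-\langle\alpha,\mathfrak H\beta\rangle\big|\le C\|\alpha\|_{H^1}\big(\delta^\nu\|\beta\|_{H^1}+\delta\|\beta\|_{H^2}\big). \tag{4.4}
$$

*Proof.* 1. The chain rule and $(H^0-E_D)\Phi=0$ give
$$
(H_\pm-E_D)J_\pm\beta_\pm=\delta^2\Big[(L_\pm\Phi)^\top\beta_\pm-2\sum_i(\partial_i\Phi)^\top\partial_i\beta_\pm\Big]+O\Big(\delta^3e^{-\gamma|z\mp d/2|}\sum_{|m|\le2}|\partial^m\beta_\pm|\Big), \tag{4.5}
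$$
where
$$
L_\pm=-2\sum_{i,k=1}^2(\partial_iu_{\pm,k})\,\partial_i\partial_k\pm\sum_{i=1}^2(\partial_ih)\,\partial_i\partial_z .
$$
Here $\Phi$ and its derivatives are evaluated at $F_\pm(x,z)$, and all other functions at $\delta x$. Since $\mu<\gamma$, the first bound in (4.2) follows. The second holds because $\Phi\circ F_\pm=O(\delta)$ on the support of $V_\mp$.

2. We pair (4.5) with $J_\pm\alpha_\pm$ and integrate in $z$. The terms that result have the form treated in Lemma 4.1, with $\|a\|_{W^{1,1}}\le C\|\alpha\|_{H^1}\|\beta\|_{H^2}$. Terms that couple opposite valleys have $k=\pm2K$, so their means vanish. Proposition 2.1 computes the other means. For $e$ the symmetric part of $\nabla u_\pm$ we have $\hat e=2\bar\partial u_\pm$.

This yields the contribution of $\mathcal D_\pm$ and $\overline{\mathcal D_\pm}$ to (4.4). In the same way,
$$\langle J_\pm\alpha_\pm,J_\pm\beta_\pm\rangle=\langle\alpha_\pm,\beta_\pm\rangle+O(\delta)\|\alpha\|_{H^1}\|\beta\|_{H^1}.$$

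3. We have
$$\int e^{-\gamma|z-d/2|-\gamma|z+d/2|}\,dz\le Cd\delta\le C\delta^\nu.$$
This bounds the overlap between the layers and proves (4.3). With (4.5), it also gives
$$\big|\langle J_\mp\alpha_\mp,(H_\pm-E_D)J_\pm\beta_\pm\rangle\big|\le C\delta^{1+\nu}\|\alpha\|\|\beta\|_*.$$
Moreover $\langle J_\pm\alpha_\pm,V_\mp J_\pm\beta_\pm\rangle=O(\delta^2)\|\alpha\|\|\beta\|$.

4. It remains to compute $\langle J_\pm\alpha_\pm,V_\pm J_\mp\beta_\mp\rangle$. Take the upper signs and write $F_+=(y,z')$. Then $F_-=(y-s,\,z'+d+h)$. On the support of $V_+$, (2.2) gives
$$
\Phi_l\circ F_-=\delta\,e^{-\gamma h}\sum_nc_l(K_n)\,e^{-iK_n\cdot s}\,e^{iK_n\cdot y-\gamma z'}+O(\delta^{1+\nu}).
$$
We integrate in $z'$ and apply Lemma 4.1. The factors $e^{-\gamma h}e^{-iK_n\cdot s}$ have bounded gradients, so we include them in $a$. Terms that couple opposite valleys again have mean zero. In the valley $K$, (2.1) and parity in $z$ show that the means are
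$$
\big\langle\Phi_j,Ve^{iK_n\cdot y-\gamma z'}\big\rangle\,c_l(K_n)=-2\varsigma\gamma\,\overline{c_j(K_n)}\,c_l(K_n).
$$
These are the entries of $w\left[\begin{smallmatrix}1&\bar\tau^n\\ \tau^n&1\end{smallmatrix}\right]$, so we obtain $T$. The lower signs give $T^*$, using the tail of $\Phi$ for $z<0$. The valley $-K$ follows by complex conjugation. This proves (4.4). ∎

## 5. Main results: resolvent expansion and magic angles

### 5.1. Resolvent expansion for $H^\delta$

**Theorem 5.1 (Resolvent expansion).** *Assume* (H1)–(H3) *and fix $M>0$. There exist $C,\delta_0>0$ with the following property. Let $\delta<\delta_0$, let $(u_\pm,h)$ be $M$-admissible, and let $\zeta\in\mathbb C$ satisfy*
$$
|\zeta|\le M,\qquad \eta:=\min\big(1,\operatorname{dist}(\zeta,\sigma(\mathfrak H))\big)\ge C\delta^\nu .
$$
*Then $H^\delta-E_D-\delta\zeta$ is invertible, and*
$$
\Big\|(H^\delta-E_D-\delta\zeta)^{-1}-\frac1\delta\,J(\mathfrak H-\zeta)^{-1}J^*\Big\|\le\frac{C\delta^{\nu-1}}{\eta^2}. \tag{5.1}
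$$

For the rigid twist we may replace $\mathcal H$ by $\mathcal H_{\rm BM}$, here and in the next corollary, since the two differ by $O(\delta)$.

**Corollary 5.2.** *Let $\widetilde H=\delta^{-1}(H^\delta-E_D)$, in the setting of Theorem 5.1.*

*(a) Every point of $[-M,M]$ that lies in one of $\sigma(\widetilde H)$, $\sigma(\mathfrak H)$ is within $C\delta^\nu$ of the other.*

*(b) For $\beta\in H^3$ and $t\in\mathbb R$,*
$$
\big\|e^{-it\widetilde H}J\beta-Je^{-it\mathfrak H}\beta\big\|\le C\delta^\nu(1+|t|)\|\beta\|_{H^3}.
$$

*Proof.* (a) Theorem 5.1 handles the points of $\sigma(\widetilde H)$. Conversely, let $\zeta\in\sigma(\mathfrak H)\cap[-M,M]$. Set $\eta=C_1\delta^\nu$ and $R=(\mathfrak H-\zeta-i\eta)^{-1}$. Choose a unit vector $\beta$ in the spectral subspace of $\mathfrak H$ for $[\zeta-\eta,\zeta+\eta]$. Then
$$\|\beta\|_{H^1}\le C,\qquad |\langle\beta,R\beta\rangle|\ge\frac1{2\eta}.$$

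By (4.3), the function $J^*J\beta-\beta$ is $O(\delta^\nu)$ in $H^{-1}$. It is also $O(1)$ in $L^2$. Both $R$ and $R^*$ map $L^2$ to $H^1$ with norm $O(1/\eta)$. Hence
$$\langle J\beta,JRJ^*J\beta\rangle=\langle\beta,R\beta\rangle+O(\delta^\nu/\eta).$$
We apply (5.1) with $M+1$ in place of $M$. For $C_1$ large it gives $\|(\widetilde H-\zeta-i\eta)^{-1}\|\ge1/(C\eta)$, which proves the claim.

(b) By (5.1) and (4.3), the operator
$$A=J(\mathfrak H-i)^{-1}-(\widetilde H-i)^{-1}J$$
is $O(\delta^\nu)$ from $H^1$ to $L^2$. Let $\beta(t)=e^{-it\mathfrak H}\beta$ and
$$y(t)=e^{it\widetilde H}(\widetilde H-i)^{-1}J(\mathfrak H-i)\beta(t).$$
Then
$$
y'(t)=ie^{it\widetilde H}A(\mathfrak H-i)^2\beta(t),\qquad y(t)-e^{it\widetilde H}J\beta(t)=-e^{it\widetilde H}A(\mathfrak H-i)\beta(t).
$$
Both right-hand sides are $O(\delta^\nu)\|\beta\|_{H^3}$. We integrate in $t$. ∎

### 5.2. The magic angle

With $b$ as in §3.3, set
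$$
\varpi=\frac{\Gamma(1/3)^3}{2\pi},\qquad \kappa_*=\frac{3\varpi|w|}{2\pi|v|}\int_{\mathbb C}b .
$$

**Theorem 5.3 (Magic angle).** *Assume* (H1)–(H3). *Let $H^\delta$ be the bilayer* (3.2), *with $2\sin(\theta/2)=\kappa\delta$ and $\kappa>0$ fixed. There exist $g,\epsilon_0>0$ such that the following holds for all $\epsilon<\epsilon_0$ and $\delta<\delta_0(\epsilon)$.*

*(a) If $\kappa=\kappa_*$, then*
$$
\emptyset\neq\sigma(H^\delta)\cap\big[E_D-2g\delta,\ E_D+2g\delta\big]\subset\big[E_D-7|w|\epsilon\delta,\ E_D+7|w|\epsilon\delta\big].
$$
*The spectral projector of this cluster is $J\Pi J^*+O_\epsilon(\delta^\nu)$. Here $\Pi$ projects onto four moiré bands of $\mathfrak H$, two in each valley.*

*(b) If $\kappa\ne\kappa_*$, then every point of $[E_D-g\delta,E_D+g\delta]$ is within $7|w|\epsilon\delta$ of $\sigma(H^\delta)$.*

The constant $g$ does not depend on $\epsilon$. In case (a) we may therefore let $\epsilon\to0$ slowly with $\delta$. The cluster then has width $o(\delta)$, while the gaps on both sides have width at least $g\delta$. Since $d$ is a continuous parameter, every sufficiently small angle, commensurate or not, is magic at a suitable distance.

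Let $\mathcal H_0$ be obtained from (4.1) and (3.2) by setting $\epsilon=0$ in $e^{-\gamma h}$ and dropping the term $g_0\operatorname{div}u_\pm$. It is independent of $\delta$, and it is periodic in $Z$ up to a phase. We prove the following in §7.

**Proposition 5.4.** *If $\kappa=\kappa_*$, then $0$ is an isolated point of $\sigma(\mathcal H_0)$ and corresponds to exactly two flat bands. If $\kappa\neq\kappa_*$, then $\sigma(\mathcal H_0)$ contains a neighborhood of $0$.*

*Proof of Theorem 5.3, assuming Theorem 5.1 and Proposition 5.4.* The sum in the formula for $u_\pm$ in (3.2) consists of azimuthal vector fields of the variable $X$, so it is divergence free. Thus $\operatorname{div}u_\pm=O(\delta)$, and
$$\|\mathcal H-\mathcal H_0\|\le6|w|\epsilon+O(\delta).$$

In case (a), choose $g$ such that $\sigma(\mathcal H_0)\cap[-3g,3g]=\{0\}$. In case (b), choose $g$ such that $[-g,g]\subset\sigma(\mathcal H_0)$. For fixed $\epsilon$, the deformation is $M$-admissible with $M$ independent of $\delta$. The statements on the spectrum now follow from Corollary 5.2(a).

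To obtain the projector, we integrate (5.1) over $|\zeta|=g$. For small $\epsilon$ and $\delta$, each Floquet fiber of $\mathcal H$ has exactly two eigenvalues inside this circle, as does each fiber of $\mathcal H_0$. ∎

## 6. The resolvent expansion

We prove Theorem 5.1 in three steps.

1. In §6.1 we split a function on one layer into a modulated Dirac mode and a far component.
2. In §6.2 we do the same for the bilayer, and show that tunneling costs only $O(\delta)$.
3. In §6.3 we eliminate the far component and identify the equation for the amplitude.

### 6.1. Near and far components for one layer

**Proposition 6.1.** *Every $\psi\in H^2(\mathbb R^3)$ can be written as $\psi=J_\pm\alpha+\varphi$, with*
$$
\|\alpha\|\le C\|\psi\|,\qquad \delta\|\alpha\|_*+\|\varphi\|\le C\big(\|(H_\pm-E_D)\psi\|+\delta\|\psi\|_{H^2}\big).
$$

*Proof.* 1. We first treat the periodic operator $H^0$, one Floquet–Bloch fiber at a time. For $k=K+\xi$ with $|\xi|\le r$, write an element of the domain of $H^0_k$ as
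$$e^{i\xi\cdot x}(a_1\Phi_1+a_2\Phi_2+\phi),\qquad \phi\perp\Phi_1,\Phi_2.$$
Let $e^{i\xi\cdot x}q$ be its image under $H^0_k-E_D$. Then
$$
q=(H^0_K-E_D+2\xi\cdot D+|\xi|^2)(a_1\Phi_1+a_2\Phi_2+\phi).
$$
We project this equation away from, and onto, the span of $\Phi_1,\Phi_2$. The eigenvalue $E_D$ of $H^0_K$ is isolated. Together with Proposition 2.1, this gives
$$
\|\phi\|_{H^2}\le C\big(\|q\|+|\xi||a|+|\xi|\|\phi\|_{H^1}\big),\qquad |v||\xi||a|\le\|q\|+C|\xi|\|\phi\|_{H^1}+|\xi|^2|a| .
$$
For $r$ small and fixed, these imply $\|\phi\|+|\xi||a|\le C\|q\|$.

The same argument applies near $-K$. For the remaining $k$, (H2) and compactness give a uniform bound on $(H^0_k-E_D)^{-1}$. On those fibers we assign the whole function to the far component.

2. We integrate over $k$ and use Plancherel's identity. Every $\tilde\psi\in H^2$ is then decomposed as $\tilde\psi=\Phi^\top A(x)+\tilde\varphi$, where $\widehat A$ is supported in $|\xi|\le r$ and
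$$
\|A\|\le C\|\tilde\psi\|,\qquad \|\nabla A\|_{H^1}+\|\tilde\varphi\|\le C\|(H^0-E_D)\tilde\psi\|. \tag{6.1}
$$

3. Now take $\tilde\psi=\psi\circ F_\pm^{-1}$. Since $DF_\pm=I+O(\delta)$ and $D^2F_\pm=O(\delta^2)$,
$$
\|(H^0-E_D)\tilde\psi\|\le C\big(\|(H_\pm-E_D)\psi\|+\delta\|\psi\|_{H^2}\big).
$$
Set $\varphi=\tilde\varphi\circ F_\pm$ and $\alpha(X)=\delta^{-1}A(\delta^{-1}X+u_\pm(X))$. Then $\psi=J_\pm\alpha+\varphi$. By the chain rule,
$$\|\alpha\|\le C\|A\|,\qquad \delta\|\alpha\|_*\le C\big(\delta\|A\|+\|\nabla A\|_{H^1}\big).$$
The result follows from (6.1). ∎

### 6.2. Near and far components for the bilayer

**Proposition 6.2.** *For $\delta$ small, every $\psi\in H^2(\mathbb R^3)$ can be written as $\psi=J\alpha+\varphi$, with*
$$
\delta\|\alpha\|_*+\|\varphi\|\le C\big(\|(H^\delta-E_D)\psi\|+\delta\|\psi\|\big).
$$

*Proof.* 1. Let $q=(H^\delta-E_D)\psi$ and $R_0=(-\Delta-E_D)^{-1}$. Define
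$$
\psi_\pm=R_0\big(\tfrac12q-V_\pm\psi\big).
$$
Then $\psi=\psi_++\psi_-$ and $\|\psi_\pm\|_{H^2}\le C(\|q\|+\|\psi\|)$. Furthermore,
$$
(H_\pm-E_D)\psi_\pm=\tfrac12q-V_\pm\psi_\mp . \tag{6.2}
$$
Set
$$N=\|q\|+\delta\|\psi\|,\qquad I=\|V_+\psi_-\|+\|V_-\psi_+\|.$$
By Proposition 6.1, $\psi_\pm=J_\pm\alpha_\pm+\varphi_\pm$, with
$$
\delta\|\alpha_\pm\|\le CN,\qquad \delta\|\alpha_\pm\|_*+\|\varphi_\pm\|\le C(N+I). \tag{6.3}
$$
It suffices to prove that $I\le CN$.

2. By (4.2) and the first bound in (6.3), the near components satisfy
$$\|V_\mp J_\pm\alpha_\pm\|\le CN.$$

3. By (6.2), the far components satisfy $\varphi_\pm=R_0(\frac12q+q_\pm)$, where
$$
q_\pm=-V_\pm\psi_\mp-V_\pm\varphi_\pm-(H_\pm-E_D)J_\pm\alpha_\pm .
$$
The first two terms are supported within bounded distance of the plane $z=\pm d/2$. With (4.2) and (6.3), this gives
$$\big\|e^{\mu|z\mp d/2|}q_\pm\big\|\le C(N+I).$$

The kernel of $R_0$ is $e^{-2\mu r}/(4\pi r)$, where $r$ is the distance between the two points. By Young's inequality, $R_0$ is bounded on $L^2$ with the weight $e^{\mu|z\mp d/2|}$, uniformly in $d$. This weight is at least $C^{-1}e^{\mu d}$ on the support of $V_\mp$. Therefore
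$$
\|V_\mp\varphi_\pm\|\le C\|q\|+Ce^{-\mu d}(N+I).
$$

4. Steps 2 and 3 yield $I\le CN+Ce^{-\mu d}I$. For $d$ large we conclude that $I\le CN$. ∎

The large tunneling amplitude $e^{-\mu d}$ only multiplies quantities that are already small. This is why it does not enter the expansion.

### 6.3. Proof of Theorem 5.1

1. Let $\psi\in H^2$, and define $q$ by $(H^\delta-E_D-\delta\zeta)\psi=\delta q$. Put $N=\|\psi\|+\|q\|$. By Proposition 6.2,
$$
\psi=J\alpha+\varphi,\qquad \|\alpha\|_{H^1}\le CN,\qquad \|\varphi\|\le C\delta N. \tag{6.4}
$$
We estimate the defect in the effective equation,
$$\mathcal E=(\mathfrak H-\zeta)\alpha-J^*q.$$
By (6.4), $\|\mathcal E\|\le CN$.

2. For $\beta\in H^2$,
$$
\langle\beta,J^*q\rangle=\delta^{-1}\big\langle(H^\delta-E_D-\delta\bar\zeta)J\beta,\ J\alpha+\varphi\big\rangle .
$$
By (4.2) and (6.4), the contribution of $\varphi$ is $O(\delta N\|\beta\|_*)$. We evaluate the contribution of $J\alpha$ with (4.3) and (4.4). This gives
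$$
|\langle\beta,\mathcal E\rangle|\le CN\big(\delta^\nu\|\beta\|_{H^1}+\delta\|\beta\|_{H^2}\big). \tag{6.5}
$$

3. Given $\beta\in H^1$, split it at frequency $\delta^{-1/2}$. The low part has $H^2$ norm at most $C\delta^{-1/2}\|\beta\|_{H^1}$, and we apply (6.5) to it. The high part has $L^2$ norm at most $\delta^{1/2}\|\beta\|_{H^1}$, and for it we use $\|\mathcal E\|\le CN$. Since $\nu\le\frac12$, we obtain
$$\|\mathcal E\|_{H^{-1}}\le C\delta^\nu N.$$

4. The operator $(\mathfrak H-\bar\zeta)^{-1}$ maps $L^2$ to $H^1$ with norm $O(1/\eta)$. By duality, $\|(\mathfrak H-\zeta)^{-1}\mathcal E\|\le C\delta^\nu N/\eta$. Combining this with (6.4) gives
$$
\big\|\psi-J(\mathfrak H-\zeta)^{-1}J^*q\big\|\le\frac{C\delta^\nu}{\eta}\big(\|\psi\|+\|q\|\big). \tag{6.6}
$$
When $\eta$ exceeds a large multiple of $\delta^\nu$, (6.6) implies $\|\psi\|\le C\|q\|/\eta$ for every $\psi\in H^2$. Since $H^\delta$ is self-adjoint, $H^\delta-E_D-\delta\zeta$ is invertible. Inserting this bound on $\|\psi\|$ in (6.6) proves (5.1). ∎

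## 7. Flat bands

We prove Proposition 5.4. We work in the variable $Z=i\kappa X$, and from now on $\bar\partial$ means $\partial/\partial\bar Z$. Thus $D_{X_1}+iD_{X_2}=-2\kappa\bar\partial$. The character $\chi(\lambda)=e^{iK\cdot\lambda}$ of $\Lambda$ satisfies
$$\chi^3=1,\qquad \chi(\tau\lambda)=\chi(\bar\lambda)=\chi(\lambda).$$

### 7.1. Reduction to a chiral operator

On the support of $b(\cdot-p)$ we have $s=p$. Since $e^{-iK_n\cdot s_0}=\bar\tau^n$, the sum over $n$ in (4.1) equals
$$
3\bar\chi(\lambda)\begin{bmatrix}0&0\\1&0\end{bmatrix}\ \text{ at } s=s_0+\lambda,\qquad 3\bar\chi(\lambda)\begin{bmatrix}0&1\\0&0\end{bmatrix}\ \text{ at } s=-s_0+\lambda .
$$
Hence $\mathcal H_0$ only couples opposite sublattices. We order the components by sublattice and obtain
$$
\mathcal H_0=-2v\kappa\begin{bmatrix}0&\mathbf D^*\\ \mathbf D&0\end{bmatrix},\qquad
\mathbf D=\begin{bmatrix}\bar\partial+a&-\mu_+\\-\mu_-&\bar\partial-a\end{bmatrix},
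$$
where
$$
\mu_\pm(Z)=\frac{3w}{2v\kappa}\sum_{\lambda\in\Lambda}\chi(\lambda)^{\mp1}\,b(Z\mp s_0-\lambda).
$$

The term $a$ comes from the strain. It is supported in the discs of radius $\frac14$ about $\mathbb H$. Write $\xi=Z-p$ in the disc about $p$, and regard $f$ as a function of $|\xi|$. By (3.2), $a$ is a fixed constant times $f'(|\xi|)\bar\xi^2/|\xi|$. This function equals
$$
\bar\partial\Big(2\xi^{-3}\int_0^{|\xi|}r^4f'(r)\,dr\Big).
$$
The integral vanishes for $|\xi|\le\frac18$. It also vanishes for $|\xi|$ near $\frac14$, because $\int r^3f\,dr=0$.

Therefore $a=\bar\partial\phi$, where $\phi$ is smooth, $\Lambda$-periodic, and zero on the supports of $\mu_\pm$. Conjugation by $\operatorname{diag}(e^{\phi},e^{-\phi})$ removes $a$ and leaves $\mu_\pm$ unchanged.

We say that $\psi$ has *multiplier* $\omega$ if $\psi(Z+\lambda)=\omega(\lambda)\psi(Z)$ for all $\lambda\in\Lambda$. The Floquet fibers of $\mathbf D$ are indexed by the unitary characters $\omega$ of $\Lambda$. The fiber $\mathbf D_\omega$ acts on pairs $(\psi_+,\psi_-)$ with multipliers $(\omega\bar\chi,\omega)$. Its kernel is isomorphic to the space of such pairs that solve
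$$
\bar\partial\psi_+=\mu_+\psi_-,\qquad \bar\partial\psi_-=\mu_-\psi_+ . \tag{7.1}
$$

### 7.2. Reduction to meromorphic functions

Set
$$m=\frac{3w}{2\pi v\kappa}\int b,\qquad\text{so that}\qquad |m|\,\varpi=\kappa_*/\kappa.$$

**Lemma 7.1.** *Solutions of* (7.1) *correspond bijectively to pairs of meromorphic functions $(f_+,f_-)$ with the same multipliers, such that $f_\pm$ has at most simple poles, all in $\pm s_0+\Lambda$, and*
$$
\operatorname{Res}_{s_0}f_+=m\,f_-(s_0),\qquad \operatorname{Res}_{-s_0}f_-=m\,f_+(-s_0). \tag{7.2}
$$

*Proof.* Let $\xi=Z-s_0$. In the disc $|\xi|<\frac14$, the function $\mu_+$ is radial and $\mu_-=0$. In particular $\psi_-$ is holomorphic there. Let
$$m(r)=\frac1\pi\int_{|\xi|<r}\mu_+.$$
Then $m(|\xi|)/\xi$ is smooth and its $\bar\partial$-derivative is $\mu_+$. Also $m(r)=m$ for $r\ge\frac18$.

The first equation in (7.1) therefore says that $\psi_+-m(|\xi|)\xi^{-1}\psi_-$ is holomorphic in the disc. Equivalently,
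$$
f_+=\psi_++\frac{m-m(|\xi|)}{\xi}\,\psi_-
$$
is meromorphic there, with at most a simple pole at $s_0$, of residue $m\psi_-(s_0)$. Moreover $f_+=\psi_+$ for $|\xi|\ge\frac18$.

We make this modification in all translates of the disc. We make the corresponding modification of $\psi_-$ in the discs about $-s_0+\Lambda$. The two families of discs are disjoint, so $\psi_-(s_0)=f_-(s_0)$ and $\psi_+(-s_0)=f_+(-s_0)$. This gives (7.2). The same formulas recover a smooth solution of (7.1) from $(f_+,f_-)$. ∎

For $\omega\neq1$, Fourier series show that $\bar\partial$ is invertible on functions with multiplier $\omega$. So there is a unique meromorphic function $G_\omega$ with multiplier $\omega$, simple poles on $\Lambda$ only, and residue $1$ at $0$. Uniqueness gives $G_{\bar\chi}(Z)=-G_\chi(-Z)$.

**Lemma 7.2.** *We have $G_\chi(2s_0)=0$ and $G_\chi'(2s_0)=\varpi^2$.*

*Proof.* 1. Uniqueness also gives
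$$G_\chi(\tau Z)=\bar\tau G_\chi(Z),\qquad G_\chi(Z)=-\overline{G_\chi(-\bar Z)}.$$
Let $p=2s_0$. Then $\tau p=p+2\tau^2$ and $\chi(2\tau^2)=\tau$. The first identity yields $\bar\tau G_\chi(p)=\tau G_\chi(p)$, so $G_\chi(p)=0$. The second shows that $G_\chi'$ is real on the imaginary axis, and in particular at $p$.

2. The function $G_\chi^3$ is elliptic. By rotation symmetry, $G_\chi^3=Z^{-3}+O(1)$ at $0$. Hence
$$G_\chi^3=-\tfrac12\big(\wp'-\wp'(p)\big),$$
where $\wp$ is the Weierstrass function of $\Lambda$. For this lattice $g_2=0$ and $g_3=\varpi^6$ [DLMF, §23.5(v)].

Since $\tau p\equiv p$ modulo $\Lambda$ and $\wp(\tau Z)=\tau\wp(Z)$, we have $\wp(p)=0$. It follows that $\wp'(p)^2=-g_3$. From $\wp''=6\wp^2$ we get
$$\wp'(p+\xi)-\wp'(p)=-2g_3\xi^3+O(\xi^4).$$
Therefore $G_\chi'(p)^3=\varpi^6$. As $G_\chi'(p)$ is real, it equals $\varpi^2$. ∎

### 7.3. Proof of Proposition 5.4

1. Let $\omega\notin\{1,\chi\}$. Then $f_-=r\,G_\omega(Z+s_0)$ for some $r\in\mathbb C$, and the first condition in (7.2) determines $f_+$ uniquely. We claim that
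$$
f_+(Z)=m\,r\,G_{\bar\chi}(Z-s_0)\,G_\omega(Z+s_0).
$$
Indeed, this function has multiplier $\omega\bar\chi$ and the required residue at $s_0$. It has no pole at $-s_0$, because $G_{\bar\chi}(-2s_0)=0$.

By Lemma 7.2, $f_+(-s_0)=mr\varpi^2$. The second condition in (7.2) becomes
$$r=m^2\varpi^2r.$$
So $\ker\mathbf D_\omega$ has dimension one if $\kappa=\kappa_*$, and is trivial otherwise.

2. Let $\omega=1$. Then $f_-$ is elliptic with at most one simple pole per cell, so it is a constant $r$. The first condition in (7.2) gives $f_+=mr\,G_{\bar\chi}(Z-s_0)$. The second holds because $f_+(-s_0)=0$.

For $\omega=\chi$ we find in the same way $f_+=r$ and $f_-=mr\,G_\chi(Z+s_0)$. In both cases the kernel has dimension one for every $\kappa$.

3. Each $\mathbf D_\omega$ is a bounded perturbation of $\bar\partial$ on a torus, so it is Fredholm of index zero. Its singular values $\ell_1(\omega)\le\ell_2(\omega)\le\cdots$ are continuous in $\omega$. The Floquet eigenvalues of $\mathcal H_0$ are $\pm2|v|\kappa\,\ell_j(\omega)$.

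If $\kappa=\kappa_*$, then $\ell_1\equiv0$ and $\ell_2>0$ everywhere. By compactness, $\min\ell_2>0$. Thus $\mathcal H_0$ has exactly two flat bands at $0$, separated from the rest of its spectrum.

If $\kappa\neq\kappa_*$, then $\ell_1$ vanishes at $\omega=1$ but not identically. Its range is a nontrivial interval starting at $0$, so $\sigma(\mathcal H_0)$ contains a neighborhood of $0$. ∎
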